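\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\SS{\mathbb S}\def\TT{\mathbb T}
\def\d{{\rm d}}\def\e{{\rm e}}\def\Ric{{\rm Ric}}\def\Hess{{\rm Hess}}
\def\Vol{{\rm Vol}}\def\pr{{\rm pr}}\def\nn{\nabla}\def\pp{\partial}\def\vv{\varepsilon}

\title{\bf Transportation-Cost Inequalities Without Lipschitz Transport Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $L=\Delta+Z$ on a complete Riemannian manifold. A lower bound on $\Ric-\nn Z$ gives the Talagrand inequality on the path space of the $L$-diffusion, and on flat space this is explained by a Lipschitz map from the Wiener space. We prove that in general there is no such map. For every $d\ge3$ there is an example on $\R^d$ with $\Ric-\nn Z\ge 1/2$ in which the invariant measure, the heat kernels and the laws of the paths are not Lipschitz images of any Gaussian measure, whatever its dimension and whatever the Lipschitz constant. Among metrics with $\Ric\ge d-1$ on $\SS^d$, $d\ge5$, the best constant is unbounded. So the Riemannian contraction conjectures of E.~Milman fail even up to a factor depending on the dimension. The same construction shows that Gromov's waist inequality in codimension $3\le k\le d-3$ does not extend to $\Ric\ge d-1$ with any constant.
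\end{abstract}

\section{Introduction}

Talagrand \cite{T} proved that the standard Gaussian measure $\gamma_N$ on $\R^N$ satisfies $W_2(f\gamma_N,\gamma_N)^2\le2\gamma_N(f\log f)$ for every probability density $f$. This inequality passes to Lipschitz images, as do the log-Sobolev, isoperimetric and waist inequalities. One Lipschitz map from a Gaussian space therefore proves all of them at once. Caffarelli \cite{C} found such a map onto every uniformly log-concave measure on $\R^d$. For other constructions see \cite{KM}, \cite{MS} for maps defined on the Wiener space, and \cite{FMS} for perturbation results on manifolds. Under a lower bound on the Ricci curvature, the Talagrand inequality is proved by coupling or semigroup arguments instead. Our aim is to decide whether a Lipschitz map exists there as well.

Let $M$ be a connected complete Riemannian manifold with distance $\rho$, and let $L=\Delta+Z$ for a smooth vector field $Z$ such that
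\begin{equation}\label{C}\Ric-\nn Z\ge-K\end{equation}
for some $K\in\R$. Let $P_T(o,\cdot)$ be the law at time $T$ of the $L$-diffusion started at $o$, and let $\Pi_o^T$ be its law on $C([0,T];M)$. This space carries the uniform distance $\rho_\infty$. Extending \cite{WZ,FWW}, Wang \cite{W} proved that \eqref{C}, together with the convexity of the boundary if there is one, is equivalent to the validity for all $o$ and $T$ of
\begin{equation}\label{T2}
W_{2,\rho_\infty}(F\Pi_o^T,\Pi_o^T)^2\le\frac2K(\e^{2KT}-1)\,\Pi_o^T(F\log F),\qquad F\ge0,\ \Pi_o^T(F)=1.
\end{equation}

For a probability measure $\nu$ on a complete separable metric space $E$, let $\ell(\nu)\in[0,\infty]$ be the infimum of all $C$ such that $\nu$ is a weak limit of measures $\Theta_*\gamma_N$, where $N$ is arbitrary and $\Theta:\R^N\to E$ is $C$-Lipschitz. We have $\ell(\nu)\le C$ whenever $\nu$ is the image of the Wiener measure under a map, adapted or not, which is $C$-Lipschitz in the Cameron--Martin directions (Lemma \ref{L1}). The measure $\nu$ satisfies the Talagrand inequality with constant $2\ell(\nu)^2$, cf.\ \cite[Section 2]{DGW}. On $\R^d$, or on a convex domain of it, the It\^o map and Gronwall's lemma give $\ell(\Pi_o^T)^2\le(\e^{2KT}-1)/K$, which recovers \eqref{T2} with its exact constant. Our main result shows that on manifolds not even the finiteness of $\ell$ survives.

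\begin{thm}\label{T1}
Let $d\ge3$ and $\kappa\in(0,1)$. There is a smooth function $u\ge0$ on $\R^d$ with the following properties. Equip $M=\R^d$ with the complete metric $g=\e^{2u}|\d x|^2$, and write the operator $\e^{-2u}\sum_i(\pp_i^2-x_i\pp_i)$ as $L=\Delta_g+Z$. Let $\mu=\e^{2u}\gamma_d/\gamma_d(\e^{2u})$ be its reversible probability measure.
\begin{enumerate}
\item[$(1)$] $\Ric-\nn Z\ge\kappa$. In particular, $\Pi_o^T$ satisfies the Talagrand inequality with constant $2/\kappa$ for all $o$ and $T$.
\item[$(2)$] $\ell(\mu)=\ell(P_T(o,\cdot))=\ell(\Pi_o^T)=\infty$ for all $o\in M$ and $T>0$.
\end{enumerate}
\end{thm}

The next result concerns Brownian motion on compact manifolds. Here $Z=0$, and $\mu_g$ is the normalized volume measure.

\begin{thm}\label{TS}
\begin{enumerate}
\item[$(1)$] For any $d\ge5$ and $A\ge1$ there is a smooth metric $g$ on $\SS^d$ with $\Ric\ge d-1$ such that
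$$\ell(\mu_g)\ge A,\qquad \ell(\Pi_o^T)\ge A\quad\text{for all }o\in\SS^d,\ T\ge1/A.$$
Every map from the round sphere to $(\SS^d,g)$ which preserves the normalized volume has Lipschitz constant at least $c_dA$, where $c_d>0$ depends only on $d$.
\item[$(2)$] For any $3\le k\le d-3$ and $A\ge1$ there are a smooth metric $g$ on $\SS^d$ with $\Ric\ge d-1$ and a Lipschitz map $f:\SS^d\to\R^k$ with piecewise smooth fibers such that
$$\sup_{y\in\R^k}\Vol_{d-k}(f^{-1}(y))\le A^{-1}\Vol(\SS^d,g).$$
\end{enumerate}
\end{thm}

E.~Milman \cite{M} conjectured two Riemannian forms of Caffarelli's theorem. The first says that a weighted metric on $\R^d$ with $\Ric-\nn Z\ge1$ is a $1$-Lipschitz image of $\gamma_d$. The second says that a metric on $\SS^d$ with $\Ric\ge d-1$ is a $1$-Lipschitz image of the round sphere. To our knowledge the closest earlier result is \cite{A}, where counterexamples to these statements are obtained by comparing eigenvalues. Eigenvalues cannot give the theorems above. For a Gaussian source of unrestricted dimension they only test the spectral gap. Under $\Ric\ge d-1$ they dominate those of the round sphere up to a dimensional factor.

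The waist theorem of Almgren and Gromov (see \cite{G}) says that a map from the round sphere to $\R^k$ has a fiber at least as large as $\SS^{d-k}$. For $k=1$ the L\'evy--Gromov inequality extends this, after normalizing the volume, to all manifolds with $\Ric\ge d-1$. By Theorem \ref{TS}(2), there is no such extension for $3\le k\le d-3$, even with a loss in the constant. Our arguments do not decide the case $k=2$. Nor do they cover $d=2$ in Theorem \ref{T1} or $d\le4$ in Theorem \ref{TS}(1).

The proof combines two facts. In Section 2 we show that an absolutely continuous Lipschitz image of a Gaussian measure has density bounded below on some ball, uniformly in the dimension of the source. In Section 3 we show that \eqref{C} allows the density with respect to the Riemannian volume to be arbitrarily small on an arbitrarily fine net, and we deduce Theorem \ref{T1}. The tool here is the conformal change of metric with a diffusion coefficient, which is used in \cite[Sections 4 and 5]{W} to treat non-convex boundaries. In Section 4 we remove the drift. Section 5 treats waists, and maps which are Lipschitz only up to an additive error.

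\section{Lipschitz images of Gaussian measures and their densities}

We first check that $\ell$ covers maps on the Wiener space. An abstract Wiener space can be identified with $(\R^{\mathbb N},\gamma_\infty)$, with Cameron--Martin space $l^2$.

\begin{lem}\label{L1}
Let $\Theta:\R^{\mathbb N}\to(E,\rho)$ be measurable. Assume that for every $h\in l^2$ we have $\rho(\Theta(\omega+h),\Theta(\omega))\le C|h|$ for a.e.\ $\omega$. Then $\ell(\Theta_*\gamma_\infty)\le C$.
\end{lem}

\begin{proof}
Let $\omega^N=(\omega_i)_{i>N}$. By Fubini's theorem, for a.e.\ $\omega$ the map $\Theta(\cdot,\omega^N)$ satisfies the Lipschitz inequality for almost every pair of points of $\R^N$. Since $E$ is complete, it agrees a.e.\ with a $C$-Lipschitz map. Its law under $\gamma_N$ is the conditional law of $\Theta$ given $\omega^N$. By the reverse martingale theorem and the zero-one law, this converges weakly to $\Theta_*\gamma_\infty$ for a.e.\ $\omega$.
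\end{proof}

Fix $m\ge1$ and put $p=m^2+1$. For $k\le m$, maps in $W^{1,p}_{loc}(\R^k;\R^m)$ are locally H\"older continuous with exponent $1-k/p$ and differentiable a.e.; see \cite{EG}. For such a map put $J\Psi=\pp_1\Psi\wedge\dots\wedge\pp_k\Psi$. Given open balls $D\subset\R^k$ and $U\subset\R^m$, define a vector-valued measure on $U$ by
$$\sigma_{D,U}(\Psi)(V)=\int_{D\cap\Psi^{-1}(V)}J\Psi(x)\,\d x,\qquad V\subset U.$$
It pairs with a $k$-form $\omega$ supported in $U$ to give $\int_D\Psi^*\omega$. We say that $\Psi$ \emph{crosses} $(D,U)$ if
$$\Psi(\pp D)\cap\bar U=\emptyset\quad\text{and}\quad\sigma_{D,U}(\Psi)\ne0.$$
For $k=0$ the set $D$ is a point, $\pp D=\emptyset$, and $\sigma_{D,U}(\Psi)$ is the Dirac measure at $\Psi$ restricted to $U$. A ball is called rational if its center and radius are.

\begin{lem}\label{L2}
Let $1\le k\le m$, let $B\subset\R^m$ be open, and let $\Psi\in W^{1,p}_{loc}(\R^k;\R^m)$. If $J\Psi\ne0$ on a subset of $\Psi^{-1}(B)$ of positive measure, then $\Psi$ crosses some pair $(D,U)$ of rational balls with $U\subset B$.
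\end{lem}

\begin{proof}
Choose $x_0$ with $y_0=\Psi(x_0)\in B$ at which $\Psi$ has an injective differential $H$. Let $H'$ be a left inverse of $H$, let $c>0$ satisfy $|Hx|\ge2c|x|$ for all $x$, and put $\tilde\Psi=H'(\Psi-y_0)$. For small $r$ take rational balls with
$$B(x_0,r)\subset D\subset B(x_0,2r),\qquad B(y_0,cr/2)\subset U\subset B(y_0,cr)\subset B.$$
On $\bar D$ we have $\Psi(x)=y_0+H(x-x_0)+o(r)$. Hence $\Psi(\pp D)\cap\bar U=\emptyset$, and $\tilde\Psi|_D$ has degree one over $B(0,r/2)$.

Fix $\vv\in(0,1/2)$ with $\vv|H|<c/8$. For small $r$, the conditions $x\in D$ and $|\tilde\Psi(x)|\le\vv r$ imply $|\Psi(x)-y_0|<cr/4$. Let $\zeta$ be a smooth $k$-form on $\R^k$ with integral one and support in $B(0,\vv r)$. Pull it back by $y\mapsto H'(y-y_0)$ and multiply by a function in $C_0^\infty(U)$ which equals one on $B(y_0,cr/4)$. The resulting form $\omega$ satisfies $\int_D\Psi^*\omega=\int_D\tilde\Psi^*\zeta=1$. Here we used the degree formula, which extends to $W^{1,p}$ by mollification.
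\end{proof}

Below, $|\nn F|$ is the operator norm, and $\E$ applied to a function on $\R^N$ denotes its $\gamma_N$-integral.

\begin{thm}\label{TG}
Let $F_j:\R^{N_j}\to\R^m$ be Lipschitz maps with $\sup_j\E|\nn F_j|^p<\infty$, whose laws converge weakly to $\nu$. Let $B\subset\R^m$ be an open set such that $\nu(B)>0$ and $\nu|_B$ is absolutely continuous. Then there are a ball $U\subset B$, a constant $c>0$ and a subsequence along which
\begin{equation}\label{low}
\E\big[h(F_j)|\nn F_j|^m\big]\ge c\int_Uh(y)\,\d y\qquad\text{for all Borel }h\ge0.
\end{equation}
\end{thm}

This is a partial converse to the criterion of Bouleau and Hirsch \cite{BH}, by which full rank implies absolute continuity. For maps between spaces of equal dimension, degree theory was used to obstruct Lipschitz transport in \cite{DKK}. Here the dimension of the source is unbounded, and the main point is to exclude maps of low rank. To do so we iterate the Gaussian rotation of Maurey and Pisier \cite{P} and use hypercontractivity.

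\begin{proof}
(a) \emph{A random field.} Let $G_I$, $I\subset\{1,\dots,m\}$, be independent with law $\gamma_{N_j}$. For $x\in\TT^m=(\R/2\pi\mathbb Z)^m$ put
$$G(x)=\sum_I\Big(\prod_{i\in I}\sin x_i\prod_{i\notin I}\cos x_i\Big)G_I,\qquad\Phi_j(x)=F_j(G(x)).$$
The vector of coefficients is $\bigotimes_i(\cos x_i,\sin x_i)$. This vector and its $m$ partial derivatives are orthonormal. So for each $x$ the vectors $G(x),\pp_1G(x),\dots,\pp_mG(x)$ are independent with law $\gamma_{N_j}$. By Fubini's theorem, almost surely $\pp_i\Phi_j=\nn F_j(G)\pp_iG$ for a.e.\ $x$. Conditioning on $G(x)$, we get
\begin{equation}\label{mom}
\E|\nn\Phi_j(x)|^p\le C,\qquad \E\big[h(\Phi_j(x))|\det\nn\Phi_j(x)|\big]\le C\,\E\big[h(F_j)|\nn F_j|^m\big]
\end{equation}
with $C$ independent of $j,x,h$.

The laws of $\Phi_j(0)$ are tight. By Morrey's inequality, a subsequence of $\Phi_j$ therefore converges in law in $C(\TT^m;\R^m)$ to a field $\Phi$. Each $\Phi(x)$ has law $\nu$. The Sobolev norm is lower semicontinuous under uniform convergence, so by \eqref{mom} the restriction of $\Phi$ to any fixed translate of a coordinate torus is a.s.\ in $W^{1,p}$. Let $\Phi^k$ be the restriction to $\TT^k\times\{0\}$, regarded as a periodic map on $\R^k$. We shall prove the following for $0\le k\le m$:

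\medskip\noindent
$(H_k)$ There are balls $D\subset\R^k$ and $U\subset B$ such that $\Phi^k$ crosses $(D,U)$ with positive probability.
\medskip

Since $\nu(B)>0$, $(H_0)$ holds. Suppose that $k<m$, that $(H_k)$ holds with balls $D,U$, and that $(H_{k+1})$ fails. There are countably many rational balls, so Lemma \ref{L2} gives, almost surely,
\begin{equation}\label{rank}
J\Phi^{k+1}=0\quad\text{a.e. on }\{\Phi^{k+1}\in B\}.
\end{equation}

(b) \emph{The crossing measure does not move.} Write $\Psi_t=\Phi^{k+1}(\cdot,t)$ and $\sigma_t=\sigma_{D,U}(\Psi_t)$, so that $\Psi_0=\Phi^k$. Pairing with a countable dense family of forms, we regard $\sigma_t$ as a Borel function of $\Psi_t$ with values in $\R^{\mathbb N}$. By $(H_k)$ and continuity, there is $t\in(0,\pi/2)$ such that the event
$$\sigma_0\ne0,\qquad\Phi^{k+1}(\pp D\times[0,t])\cap\bar U=\emptyset$$
has positive probability. On this event, Stokes' formula and \eqref{rank} give
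$$\int_D\Psi_t^*\omega-\int_D\Psi_0^*\omega=\pm\int_{D\times[0,t]}(\Phi^{k+1})^*\d\omega=0$$
for every smooth $k$-form $\omega$ with compact support in $U$. To justify the formula, mollify at scale $\vv$ in the first $k$ variables and at scale $\vv'$ in the last one. Let $\vv'\to0$ and then $\vv\to0$. The convergence is uniform, and holds in $W^{1,p}$ both on the cylinder and on its two ends. We conclude that
\begin{equation}\label{eq}\P(\sigma_0=\sigma_t\ne0)>0.\end{equation}

(c) \emph{Its law has an atom.} Put $\mathbf G=(G_I)$ and $\mathbf G'=(G_{I\cup\{k+1\}})$, where $I\subset\{1,\dots,k\}$. The slices of $\Phi_j$ corresponding to $\Psi_0$ and $\Psi_t$ are one and the same function, evaluated at $\mathbf G$ and at $\cos t\,\mathbf G+\sin t\,\mathbf G'$. Nelson's theorem \cite{N}, in its two-function form, says that for any function $\varphi\ge0$,
$$\E\big[\varphi(\mathbf G)\varphi(\cos t\,\mathbf G+\sin t\,\mathbf G')\big]\le\big(\E\varphi(\mathbf G)^r\big)^{2/r},\qquad r=1+\cos t<2.$$
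Letting $j\to\infty$, we get $\E[\varphi(\Psi_0)\varphi(\Psi_t)]\le(\E\varphi(\Psi_0)^r)^{2/r}$ for bounded continuous $\varphi\ge0$. Since $\Psi_0$ and $\Psi_t$ have the same law, approximation in $L^2$ extends this to bounded Borel $\varphi\ge0$.

Suppose that the law of $\sigma_0$ has no atom other than $0$. For any $\vv>0$ we can then partition $\R^{\mathbb N}\setminus\{0\}$ into finitely many Borel sets $V_i$ with $\P(\sigma_0\in V_i)\le\vv$. Then
$$\P(\sigma_0=\sigma_t\ne0)\le\sum_i\P(\sigma_0\in V_i)^{2/r}\le\vv^{2/r-1},$$
which contradicts \eqref{eq}. So there is a non-random measure $\sigma_*\ne0$ with $\P(\sigma_0=\sigma_*)>0$.

(d) \emph{The atom contradicts absolute continuity.} We have $\sigma_*=\sigma_{D,U}(\Psi_*)$ for some $\Psi_*\in W^{1,p}$. Thus $\sigma_*$ is carried by the non-random set $\Sigma=\Psi_*(\bar D)\cap U$. Its Hausdorff dimension is at most $k/(1-k/p)<m$, so $\nu(\Sigma)=0$. Each $\Psi_0(x)$ has law $\nu$, so by Fubini's theorem $\Psi_0^{-1}(\Sigma)$ is a.s.\ a null set. Hence $|\sigma_0|(\Sigma)=0$ almost surely, which forces $\sigma_*=0$. This contradiction proves $(H_{k+1})$.

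(e) \emph{Conclusion.} Take $D,U$ from $(H_m)$. If $\Phi$ crosses $(D,U)$, then by the degree formula $\Phi|_D$ has nonzero degree over $U$. The maps which send $\pp D$ outside $\bar U$ and have nonzero degree over $U$ form an open subset of $C(\TT^m;\R^m)$. So there is $c'>0$ such that $\P(\Phi_j(D)\supset U)\ge c'$ for large $j$ in the subsequence. On this event the area formula gives
$$\int_Dh(\Phi_j)|\det\nn\Phi_j|\,\d x\ge\int_Uh\,\d y.$$
Taking expectations and using \eqref{mom}, we obtain \eqref{low}.
\end{proof}

As an application we obtain a criterion for $\ell$ to be large. It is essential that $S$ and $a$ are chosen before the manifold.

\begin{prp}\label{P}
Let $m\ge3$, let $B\subset\R^m$ be an open ball, and let $A\ge1$. There are a finite set $S\subset B$ and a number $a>0$ with the following property. Let $\nu$ be a probability measure on a connected complete Riemannian manifold $E$. Let $\pi:E\to\R^m$ be smooth with bounded differential, and let $u\ge0$ be continuous on $B$. Assume that
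\begin{enumerate}
\item[{\rm(i)}] $u\ge a$ on $S$, and $\int_B\e^{4u}\d x\le A$;
\item[{\rm(ii)}] $\pi_*\nu(B)\ge1/A$, and $\pi_*\nu\le A\e^{2u}\d x$ on $B$;
\item[{\rm(iii)}] $|\d\pi|\le1$ on ${\rm supp}\,\nu$, and $|\d\pi|\le\e^{-u\circ\pi}$ on ${\rm supp}\,\nu\cap\pi^{-1}(B)$.
\end{enumerate}
Then $\ell(\nu)\ge A$.
\end{prp}

\begin{proof}
Suppose not. For each $j$ let $S_j$ be a finite $1/j$-dense subset of $B$. There are $E_j,\nu_j,\pi_j,u_j$ satisfying (i)--(iii) with $S=S_j$ and $a=j$, but with $\ell(\nu_j)<A$. For $z\in S_j$ choose a continuous $h_{j,z}\ge0$ with integral one and compact support in $B\cap B(z,1/j)\cap\{u_j>j-1\}$. Since $m\ge3$,
$$\int h_{j,z}(\pi_j)|\d\pi_j|^m\d\nu_j\le A\int h_{j,z}\,\e^{(2-m)u_j}\d x\le A\e^{1-j}.$$

Let $\Theta_j:\R^{N_j}\to E_j$ be $A$-Lipschitz and put $F_j=\pi_j\circ\Theta_j$, so that $|\nn F_j|\le A|\d\pi_j|\circ\Theta_j$. Choose the law of $\Theta_j$ so close to $\nu_j$ that the law of $F_j$ is within Prokhorov distance $1/j$ of $(\pi_j)_*\nu_j$, and
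\begin{equation}\label{up}
\E|\nn F_j|^p\le2A^p,\qquad\E\big[h_{j,z}(F_j)|\nn F_j|^m\big]\le2A^{m+1}\e^{1-j},\quad z\in S_j.
\end{equation}
By the Gaussian Poincar\'e inequality the variances of the $F_j$ are bounded. Then (ii) shows that their means are bounded too. So along a subsequence their laws converge to some $\nu_\infty$, and so do the measures $(\pi_j)_*\nu_j$. By (i) and (ii), the latter have densities on $B$ which are bounded in $L^2(B)$. Hence $\nu_\infty|_B$ is absolutely continuous and $\nu_\infty(B)\ge1/A$.

Take $U$ and $c$ from Theorem \ref{TG}. For large $j$ some $h_{j,z}$ is supported in $U$, and then \eqref{low} contradicts \eqref{up}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

In the computations below, $\Delta$ and $\nn$ applied to functions on $\R^m$ are Euclidean unless they carry a subscript. If $g=\e^{2u}g_0$ in dimension $m$, the formulae for a conformal change \cite[Theorem 1.159]{B} give
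\begin{equation}\label{conf}
\begin{split}
&\Hess_gv=\Hess_{g_0}v-\d u\otimes\d v-\d v\otimes\d u+\langle\d u,\d v\rangle_{g_0}\,g_0,\\
&\Ric_g+(m-2)\Hess_gu=\Ric_{g_0}-(\Delta_{g_0}u)g_0-(m-2)\,\d u\otimes\d u.
\end{split}
\end{equation}
The right side of the second identity contains no Hessian of $u$. This is the known transformation rule for curvature under a time change, see \cite{S}. It lets us make $u$ large on a polar set at almost no cost in curvature.

\begin{lem}\label{L3}
Let $\Omega\subset\R^m$ be open, and let $S\subset\Omega$ be a compact set contained in finitely many affine subspaces of codimension two. For any $\Lambda\ge2$ and $a,\theta>0$ there is $0\le u\in C_0^\infty(\Omega)$ such that $u\ge a$ on $S$, $\int(\e^{\Lambda u}-1)\d x\le\theta$, and
\begin{equation}\label{sup}
\Delta u+\Lambda\big(|\nn u|+|\nn u|^2+\e^{2u}-1\big)\le\theta.
\end{equation}
\end{lem}

\begin{proof}
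Let $P_1,\dots,P_n$ be the subspaces and $r_i$ the distance to $P_i$. Fix $i$, and take $\chi\in C_0^\infty(\Omega;[0,1])$ equal to one on $S\cap P_i$ and supported in $\{r_i^2<1/10\}$. For $\tau\in(0,1/10)$ put, on this set,
$$s=r_i^2+\tau,\qquad v=\sqrt{-\log s}\ge1.$$
The constants $c,C>0$ below do not depend on $\tau$. Since $\Delta s=4$ and $|\nn s|^2=4(s-\tau)$,
$$\Delta v=-\frac{2\tau}{s^2v}-\frac{s-\tau}{s^2v^3}\le-\frac1{sv^3}\le-cs^{-3/4},\qquad|\nn v|\le s^{-1/2},\qquad v\le Cs^{-1/4}.$$
Put $V_i=\chi^3v$ and $Y=\chi s^{-1/4}$. Then
$$V_i\le CY,\qquad|\nn V_i|\le C(Y+Y^2),\qquad\Delta V_i\le-cY^3+C(Y+Y^2).$$
The cubic term dominates, so $\Delta V_i+\Lambda|\nn V_i|+\Lambda^2(V_i+nV_i^2)\le C$. Also $\int V_i\,\d x\le C$, because $r_i^{-1/2}$ is locally integrable. Thus $V=\sum_iV_i$ satisfies
$$\Delta V+\Lambda|\nn V|+\Lambda^2(V+V^2)\le C,\qquad\int V\d x\le C,\qquad V|_S\ge\sqrt{-\log\tau}.$$

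For $\eta\in(0,1)$ let $w=1+\eta V$ and $u=\Lambda^{-1}\log w$. We have $\Delta u+\Lambda|\nn u|^2=\Delta w/(\Lambda w)$ and $\e^{2u}-1\le\e^{\Lambda u}-1=\eta V$. So the left side of \eqref{sup} is at most
$$\frac\eta{\Lambda w}\big\{\Delta V+\Lambda|\nn V|+\Lambda^2Vw\big\}\le C\eta.$$
Choose first $\eta$ with $C\eta\le\theta$, and then $\tau$ so small that $u\ge a$ on $S$.
\end{proof}

To handle heat kernels we use the Harnack inequality of \cite{W97}: if $\Ric-\nn Z\ge0$, then for bounded measurable $f\ge0$,
\begin{equation}\label{H}
(P_tf(x))^2\le P_tf^2(y)\,\e^{\rho(x,y)^2/(2t)}.
\end{equation}
Let $\mu$ be a reversible probability measure, and let $p_T$ be the heat kernel with respect to $\mu$. Let $Q$ be a Borel set of positive measure and diameter at most $R$. Then for $o,y\in Q$ and any Borel set $V$,
\begin{equation}\label{HK}
p_T(o,y)\le\frac{\e^{R^2/T}}{\mu(Q)},\qquad P_T(o,V)\ge\e^{-R^2/(2T)}\big\{(\mu(V)-\mu(Q^c))^+\big\}^2.
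\end{equation}
Indeed, integrating \eqref{H} with $t=T/2$ over $y\in Q$ gives $\|p_{T/2}(x,\cdot)\|_{L^2(\mu)}^2\le\e^{R^2/T}/\mu(Q)$ for $x\in Q$. The first bound follows by the Schwarz inequality. The second follows from \eqref{H} and
$$\mu(V)=\mu(P_T1_V)\le\mu(Q^c)+\sup_QP_T1_V.$$

\begin{proof}[Proof of Theorem \ref{T1}]
(a) \emph{Curvature.} For smooth $u\ge0$, the metric $g=\e^{2u}|\d x|^2$ is complete, and $Z=-\nn_gW$ with $W=(d-2)u+|x|^2/2$. By \eqref{conf},
\begin{equation}\label{curv}
\Ric-\nn Z=\Ric_g+\Hess_gW\ge\big\{1-\Delta u-(d-2)|\nn u|^2-3|x||\nn u|\big\}|\d x|^2.
\end{equation}

(b) \emph{Bounds independent of $u$.} Call a smooth $u\ge0$ admissible if $\int(\e^{4du}-1)\d x\le1$ and $\Ric-\nn Z\ge0$. For such $u$ we have $1\le\gamma_d(\e^{2u})\le\gamma_d(\e^{4u})\le2$, so
\begin{equation}\label{mu}
\tfrac12\gamma_d\le\mu\le\e^{2u}\d x,\qquad\mu(V)\le\sqrt{2\gamma_d(V)}.
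\end{equation}
The Euclidean gradient of $\rho(o,\cdot)$ is at most $\e^u$. By Morrey's inequality in $W^{1,4d}$, the $\rho$-diameter of any given Euclidean ball is bounded uniformly over admissible $u$.

Let $B_j=B(3je_1,1)$, $j\ge1$. Choose a Euclidean ball $Q_j$ containing $B_j$ and $\bar B(0,j)$, so large that $\sqrt{2\gamma_d(Q_j^c)}\le\gamma_d(B_j)/4$. By \eqref{HK} and \eqref{mu} there is $A_j\ge j$ such that, for every admissible $u$,
\begin{equation}\label{Aj}
\int_{B_j}\e^{4u}\d x\le A_j,\qquad\nu(B_j)\ge1/A_j,\qquad\nu\le A_j\e^{2u}\d x\ \text{ on }B_j.
\end{equation}
This holds for $\nu=\mu$, and for $\nu=P_T(o,\cdot)$ whenever $|o|\le j$ and $T\ge1/j$.

(c) \emph{Construction.} Let $S_j$ and $a_j$ be given by Proposition \ref{P} for $m=d$, $B_j$ and $A_j$. Lemma \ref{L3}, with
$$\Lambda_j=4d+3(3j+1),\qquad\theta_j=(1-\kappa)2^{-j},$$
gives $u_j\in C_0^\infty(B_j)$ with $u_j\ge a_j$ on $S_j$. Put $u=\sum_ju_j$, a locally finite sum with disjoint supports. On $B_j$, by \eqref{sup}, the expression in braces in \eqref{curv} is at least
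$$1-\theta_j+\Lambda_j(\e^{2u}-1)\ge\kappa\e^{2u}.$$
Outside these balls it equals one and $u=0$. So $\Ric-\nn Z\ge\kappa$, and with \eqref{T2} this proves (1).

Since $\sum_j\theta_j\le1$, the function $u$ is admissible. Let $\nu$ be $\mu$ or $P_T(o,\cdot)$. Then \eqref{Aj} holds for all large $j$. The identity map $\pi:(M,g)\to\R^d$ has $|\d\pi|=\e^{-u}$. So Proposition \ref{P} gives $\ell(\nu)\ge A_j\ge j$ for all large $j$. Finally, evaluation at time $T$ is $1$-Lipschitz for $\rho_\infty$, so $\ell(\Pi_o^T)\ge\ell(P_T(o,\cdot))=\infty$.
\end{proof}

\section{The case without drift}

We now realize the weight as the volume of a small spherical fiber. This device goes back to \cite{SY,L}. In \cite{HNW} small fibers are used to produce Ricci limit spaces with dense topological singularities. In our construction the topology does not change.

\begin{prp}\label{PS}
Let $m\ge3$, $q\ge2$ and $d=m+q$, and let $\Omega$ be the open unit ball of $\R^m$. Let $0\le u\in C_0^\infty(\Omega)$ satisfy \eqref{sup} and $\int(\e^{\Lambda u}-1)\d x\le\theta$, with $\Lambda=m^2$ and $\theta=1$. Then there are a smooth metric $g$ on $\SS^d$ with $\Ric\ge1$ and a $1$-Lipschitz map $\pr:\SS^d\to\bar\Omega$ with the following properties, where $C$ depends only on $m$.
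\begin{enumerate}
\item[$(1)$] Over $\Omega$, the map $\pr$ is smooth and $|\d\,\pr|\le\e^{-u\circ\pr}$.
\item[$(2)$] $\pr_*\mu_g\le C\e^{2u}\d x$ and $\pr_*\mu_g(B(0,1/2))\ge1/C$.
\item[$(3)$] If $Y\subset\bar\Omega$ is a finite union of segments, with Euclidean length element $\d s$, then
$$\Vol_{q+1}(\pr^{-1}(Y))\le C\,\Vol(\SS^d,g)\int_Y\e^{(3-m)u}\d s.$$
\end{enumerate}
\end{prp}

\begin{proof}
Put $\lambda=2/(1+|x|^2)\in[1,2]$. With the metric $g_0=\lambda^2|\d x|^2$, the ball $\bar\Omega$ is a hemisphere. If $t$ is the distance to its boundary, then $g_0=\d t^2+\cos^2t\,g_{\SS^{m-1}}$. Fix a smooth concave nondecreasing function $h_0$ on $[0,\infty)$ which equals $\sin$ near $0$ and is constant on $[2,\infty)$. Let $h(t)=\vv h_0(t/\vv)$, with $\vv$ so small that the collar $\{t\le2\vv\}$ misses ${\rm supp}\,u$ and $\bar B(0,1/2)$. On $\Omega\times\SS^q$ define
$$g=g_1+\varphi^2g_{\SS^q},\qquad g_1=\e^{2u}g_0,\qquad\varphi=h(t)\,\e^{-(m-2)u/q}.$$
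Near $t=0$ this is
$$\d t^2+\vv^2\sin^2(t/\vv)\,g_{\SS^q}+\cos^2t\,g_{\SS^{m-1}}.$$
So $g$ extends smoothly to the join $\SS^{m-1}*\SS^q=\SS^d$. Let $\pr$ be the projection onto $\bar\Omega$. It is $1$-Lipschitz and satisfies (1).

Up to a common constant factor, the volume element over $\Omega$ and the volume element over a segment are
$$(h/\max h)^q\lambda^m\e^{2u}\,\d x\qquad\text{and}\qquad(h/\max h)^q\lambda\,\e^{(3-m)u}\,\d s.$$
The first has mass at least $|B(0,1/2)|$ on $B(0,1/2)$, and total mass at most $2^m(|\Omega|+1)$. This gives (2) and (3).

The Ricci tensor of a warped product has no mixed part. Its horizontal and vertical parts are \cite[Proposition 9.106]{B}
\begin{equation}\label{warp}
\Ric_{g_1}-\frac q\varphi\Hess_{g_1}\varphi\qquad\text{and}\qquad\Big\{(q-1)\frac{1-|\d\varphi|_{g_1}^2}{\varphi^2}-\frac{\Delta_{g_1}\varphi}\varphi\Big\}g.
\end{equation}

In the collar, $u=0$ and $\Hess_{g_0}h=h''\d t^2-h'\tan t\,(g_0-\d t^2)\le0$. So the horizontal part is at least $m-1$. The vertical part is at least $\vv^{-2}\inf(1-h_0'^2)/h_0^2$, and this infimum is positive.

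Outside the collar $h$ is a constant multiple of $\vv$. As $u$ is fixed and $q\ge2$, the vertical part tends to $+\infty$ uniformly as $\vv\to0$. By \eqref{conf}, the horizontal part equals
$$(m-1-\Delta_{g_0}u)g_0-\Big(m-2+\frac{(m-2)^2}q\Big)\d u\otimes\d u.$$
We have $\Delta_{g_0}u=\lambda^{-2}\{\Delta u+(m-2)\langle\nn\log\lambda,\nn u\rangle\}$ and $|\nn\log\lambda|\le1$. So by \eqref{sup} the horizontal part is at least
$$\big\{m-1-\lambda^{-2}\big(\Delta u+\Lambda|\nn u|+\Lambda|\nn u|^2\big)\big\}g_0\ge\Big\{m-2+\frac\Lambda4(\e^{2u}-1)\Big\}g_0\ge g_1.$$
Hence $\Ric\ge1$ for small $\vv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TS}(1)]
Since $A$ is arbitrary, by scaling it suffices to obtain $\Ric\ge1$.

(a) Take $m=3$, $q=d-3$ and $B=B(0,1/2)$. By Myers' theorem, the metrics of Proposition \ref{PS} have diameter bounded in terms of $d$. Combine Proposition \ref{PS}(2) with \eqref{HK} for $Q=\SS^d$. We get $A'\ge A$, depending only on $A$ and $d$, such that
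$$\int_B\e^{4u}\d x\le A',\qquad\pr_*\nu(B)\ge1/A',\qquad\pr_*\nu\le A'\e^{2u}\d x$$
for $\nu=\mu_g$ and for all $\nu=P_T(o,\cdot)$ with $T\ge1/A$. Take $S,a$ from Proposition \ref{P} for $B$ and $A'$. Then take $u\in C_0^\infty(B)$ from Lemma \ref{L3}, and $g$ from Proposition \ref{PS}.

(b) To make the projection smooth, choose a smooth function $\beta$ with $0\le\beta'\le1$, such that $\beta(r)=r$ for $r\le1/2$ and $\beta$ is constant for $r\ge3/4$. Let $\pi$ be $\pr$ followed by $x\mapsto\beta(|x|)x/|x|$. Near $t=0$ it depends only on the $\SS^{m-1}$ coordinate, so it is smooth on $\SS^d$. Moreover $|\d\pi|\le1$, and $\pi=\pr$ on $\pi^{-1}(B)=\pr^{-1}(B)$. Thus (i)--(iii) hold with the constant $A'$, and Proposition \ref{P} gives
$$\ell(\mu_g)\ge A,\qquad\ell(\Pi_o^T)\ge\ell(P_T(o,\cdot))\ge A.$$

(c) For the last assertion it suffices to show that the uniform measure on the round sphere is a Lipschitz image of $\gamma_d$. Consider
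$$x\mapsto\big(\cos\vartheta(|x|),\ \sin\vartheta(|x|)\,x/|x|\big),$$
where $\vartheta$ is the increasing function matching the radial laws. Then $\vartheta'\sin^{d-1}\vartheta=c\,r^{d-1}\e^{-r^2/2}$. Near $0$, both $\vartheta/r$ and $\vartheta'$ are bounded. As $r\to\infty$, $\sin^d\vartheta$ is comparable to $r^{d-2}\e^{-r^2/2}$, so $\vartheta'$ is comparable to $r\sin\vartheta$ and tends to zero. Hence the map is Lipschitz.
\end{proof}

\section{Extensions to waists and to coarse maps}

So far Lemma \ref{L3} has been applied to finite sets. We now apply it to the codimension two skeleton of a fine grid, and push the fibers of a linear map close to this skeleton. Pushing a family of cycles into a skeleton is an idea of Guth \cite{Gu}. Here it makes the fibers small, because their volume carries the factor $\e^{(2-k)u}$.

\begin{proof}[Proof of Theorem \ref{TS}(2)]
Again it suffices to obtain $\Ric\ge1$. Take $m=k+1\ge4$ and $q=d-m\ge2$. Constants $C$ depend only on $m$. Fix $\delta,\sigma\in(0,1/4)$ and $a>1$.

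(a) \emph{The metric.} Let $S$ be the set of $x\in\R^m$ with $|x|\le1-\sigma$ which have at least two coordinates in $\delta\mathbb Z$. Take $u\in C_0^\infty(\Omega)$ from Lemma \ref{L3} with $u\ge a$ on $S$, and take $g$ from Proposition \ref{PS}.

(b) \emph{The map.} Let $\Gamma$ be the set of $z\in[-2,2]^m$ with at least $m-1$ coordinates in $\delta(\mathbb Z+\frac12)$. It is a finite union of segments. So $\Gamma-\Gamma$ lies in finitely many linear subspaces of dimension at most $3<m$. Choose a linear surjection $H:\R^m\to\R^k$ whose kernel, a line, lies in none of them. Then $H$ is injective on $\Gamma$.

For $\tau\in(0,\delta/4)$, call the intervals $[i\delta-\tau,i\delta+\tau]$, $i\in\mathbb Z$, short. Call the intervals $[i\delta+\tau,(i+1)\delta-\tau]$ long. Let $\xi$ be the increasing homeomorphism of $\R$ which is affine on each of these intervals and maps each long interval onto the concentric interval of length $2\tau$. Put
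$$X(x)=(\xi(x_1),\dots,\xi(x_m)),\qquad f=H\circ X\circ\pr.$$
We have $|X(x)-x|\le\sqrt m\,\delta$. The products of short and long intervals cut $\R^m$ into boxes, and on each box $H\circ X$ is affine of rank $k$. So for every $y$, the set
$$Y=\{x\in\bar\Omega:HX(x)=y\}$$
meets each box in a possibly empty segment of length at most $C\delta$. At most $C\delta^{-m}$ boxes meet $\bar\Omega$.

(c) \emph{The fibers.} Let $U_\tau$ be the set of points with at least two coordinates in short intervals. We split $Y$ into three parts.

First, if $x\in\bar\Omega\setminus U_\tau$, then $X(x)$ is within $\sqrt m\,\tau$ of $\Gamma$. Since $H$ is injective on the compact set $\Gamma$, for small $\tau$ any two points of this neighborhood with the same image under $H$ are at distance at most $\delta$. Hence $Y\setminus U_\tau$ has diameter at most $C\delta$, for every $y$. It meets at most $C$ boxes, so its length is at most $C\delta$.

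Second, a line meets the shell $\{1-2\sigma\le|x|\le1\}$ in length at most $4\sqrt\sigma$. So the part of $Y$ in this shell has length at most $C\delta^{-m}\sqrt\sigma$.

Third, if $2\tau<\sigma$, every point of $U_\tau\cap B(0,1-2\sigma)$ is within $2\tau$ of $S$. So $u\ge a-1$ there for small $\tau$. The part of $Y$ in this set has length at most $C\delta^{1-m}$.

Since $u\ge0$, $3-m\le-1$ and $q+1=d-k$, Proposition \ref{PS}(3) gives
$$\sup_y\frac{\Vol_{d-k}(f^{-1}(y))}{\Vol(\SS^d,g)}\le C\big(\delta+\delta^{-m}\sqrt\sigma+\delta^{1-m}\e^{1-a}\big).$$
The right side is as small as we like if we choose first $\delta$, and then $\sigma$ and $a$.
\end{proof}

Our examples differ from the model spaces only on small scales. One might therefore hope for a dimension-free transport theorem with an additive error. Taking products excludes this as well.

\begin{cor}
For any $C,b>0$ there is a closed manifold $M$ with $\Ric\ge1$, with normalized volume $\mu$, for which there are no $N$ and no Borel map $\Theta:\R^N\to M$ satisfying
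$$\rho(\Theta(x),\Theta(y))\le C|x-y|+b\quad\text{for all }x,y,\qquad W_{2,\rho}(\Theta_*\gamma_N,\mu)\le b.$$
\end{cor}

\begin{proof}
Let $M_0=(\SS^5,g)$ and $\pi$ be as in steps (a) and (b) of the proof of Theorem \ref{TS}(1), with $A=2C+1$. Embed $M_0$ isometrically in some $\R^n$ by Nash's theorem. Compose $\pi$ with the nearest point projection onto $M_0$, and cut off away from $M_0$. This gives a smooth compactly supported map on $\R^n$ whose differential has norm $|\d\pi|$ on $M_0$. So Proposition \ref{P} applies with $E=\R^n$, and $\ell(\mu_g)>2C$ when $\mu_g$ is regarded as a measure on $\R^n$.

Suppose that a map $\Theta$ as in the statement exists for $M=M_0^J\subset\R^{nJ}$, for every $J$. On a maximal $b/C$-separated subset of $\R^N$ it is $2C$-Lipschitz. By Kirszbraun's theorem this restriction extends to a $2C$-Lipschitz map $\tilde\Theta:\R^N\to\R^{nJ}$, and $|\tilde\Theta-\Theta|\le4b$. For the Euclidean distance, its components $\tilde\Theta_i:\R^N\to\R^n$ therefore satisfy
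$$\sum_{i=1}^JW_2\big((\tilde\Theta_i)_*\gamma_N,\mu_g\big)^2\le W_2\big(\tilde\Theta_*\gamma_N,\mu_g^{\otimes J}\big)^2\le25b^2.$$
So one of these laws is within $5b/\sqrt J$ of $\mu_g$. Letting $J\to\infty$ gives $\ell(\mu_g)\le2C$ in $\R^n$, a contradiction.
\end{proof}

\end{document}
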